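\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{topthm}{Theorem \ref{topological}}
\newtheorem*{realthm}{Theorem \ref{real}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cC{{\mathcal C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Half-Integral Harmonic Volumes]
{The Curves with Half-Integral Harmonic Volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
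The harmonic volume of a hyperelliptic curve takes only the values $0$ and $1/2$.
We prove that in each genus at most finitely many other curves have this property,
and that no real plane quartic has it.
This answers a question of Clemens up to a finite set in each genus.
\end{abstract}

\maketitle

\section{Introduction}
B. Harris \cite{Har} attached to every compact Riemann surface $X$ of genus $g\ge3$ a homomorphism
$I:(H^{\otimes3})'\to\R/\Z$, called its harmonic volume.
Here $H=H^1(X;\Z)$, and the subgroup $(H^{\otimes3})'$ is recalled in Section 2.
A hyperelliptic curve satisfies $2I=0$, and Tadokoro \cite{T1} computed its harmonic volume.
In a suitable symplectic basis $\{x_i,y_i\}$, with $z_i\in\{x_i,y_i\}$ and indices modulo $g$, it is given by
\begin{equation}\label{table}
\begin{split}
I(z_i\otimes z_j\otimes z_k)&=0,\\
I(x_i\otimes y_i\otimes z_k-x_{k+1}\otimes y_{k+1}\otimes z_k)&=
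\begin{cases}1/2&\text{if $i<k<g$ and $z_k=y_k$,}\\0&\text{otherwise,}\end{cases}
\end{split}
\end{equation}
where $i,j,k$ are distinct in the first line and $i\ne k,k+1$ in the second.
Our main theorem turns this computation into a characterization.

\begin{mainthm}
For every $g\ge3$ there is a finite subset $\mathcal E_g$ of the moduli space $\mathcal M_g$ such that the following are equivalent for all $X\notin\mathcal E_g$.
\begin{enumerate}
\item $X$ is hyperelliptic.
\item The harmonic volume of $X$ satisfies \eqref{table} in some symplectic basis.
\item The harmonic volume of $X$ satisfies $2I=0$.
\end{enumerate}
\end{mainthm}

The invariant $2I$ is the primitive part of the Abel--Jacobi image of the Ceresa cycle $X-X^-$ in the Jacobian.
The question whether its vanishing forces $X$ to be hyperelliptic goes back to Clemens \cite[Question 8.5]{Ha1}. It is recorded as open in Tadokoro's survey \cite{T2} and, for the cycle itself, in \cite[\S1.3]{SS}.
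By work of Gao and Zhang \cite{GZ}, Hain \cite{Ha3}, and Kerr and Tayou \cite{KT}, the positive-dimensional components of the locus where $2I$ is torsion are not Zariski dense in $\mathcal M_g$.
Shnidman and Sweeting \cite{SS} gave a nonvanishing criterion for curves with bad reduction.
Theorem \ref{main} says that the hyperelliptic locus is the only positive-dimensional component of the locus where $2I$ is zero.
It also implies that a non-hyperelliptic curve with rationally trivial Ceresa cycle is defined over $\overline\Q$ (Corollary \ref{chow}).

One cannot replace ``zero'' by ``torsion''. Non-hyperelliptic curves with torsion harmonic volume were found in \cite{BLLS} and \cite{Be}, and Laga and Shnidman \cite{LS} showed that all the smooth curves $y^3=x^4-12x^2+tx-12$ are of this kind.

To prove Theorem \ref{main}, we consider a family with $2I=0$ over an algebraic curve and argue in two steps.
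The first step is local. We show that the dual metric graph of every singular fiber is hyperelliptic, by answering the question of Clemens for metric graphs (Theorem \ref{graph}).
The invariant used there is a form of the tropical Ceresa class of \cite{Zha,CEL,ACM,SS}.
Corey and Li \cite{CL} and Ritter \cite{R} characterized the vanishing of related invariants when the edge lengths are indeterminates, whereas we need a statement for every choice of lengths.
The second step is global. For a family with hyperelliptic graphs, we express the height of the Ceresa cycle as the discriminant of a vector bundle, and deduce that it is nonzero unless the family is hyperelliptic or isotrivial (Theorem \ref{height}).
This step builds on Moriwaki's proof of his slope inequality \cite{M}.
In genus three, Theorem \ref{height} is known by work of Yamaki \cite{Y} and Wang \cite[\S3.2]{W}.

Tadokoro also derived \eqref{table} from the hyperelliptic mapping class group.
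Our converse has a topological form as well.

\begin{topthm}
Consider a non-isotrivial algebraic family of smooth curves of genus $g\ge3$ over a smooth connected curve.
Its fibers are hyperelliptic if and only if the section $2I$ of the associated bundle of tori is homotopic to the zero section.
\end{topthm}

We do not prove that $\mathcal E_g$ can be taken to be empty, and we have no bound for its size.
In genus three, a separate argument excludes all real curves, and hence all smooth plane quartics over $\Q$.

\begin{realthm}
Let $X$ be a compact Riemann surface of genus $3$ with an antiholomorphic involution.
Then $2I=0$ if and only if $X$ is hyperelliptic.
\end{realthm}

\tableofcontents

\section{Preliminaries}
We first recall the description of $2I$ as a volume.
Let $\Sigma$ be a closed oriented surface of genus $g\ge3$, and let $H=H^1(\Sigma;\Z)$ with its intersection pairing $(\ ,\ )$.
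The group $(H^{\otimes3})'$ is the kernel of
$a\otimes b\otimes c\mapsto((a,b)c,(b,c)a,(c,a)b)$.
Let $P$ be the kernel of
$$\kappa:\Lambda^3H\to H,\qquad a\wedge b\wedge c\mapsto(a,b)c+(b,c)a+(c,a)b.$$
The images of the tensors in \eqref{table} generate $P$, so $(H^{\otimes3})'$ maps onto $P$.

Put $J=\Hom(H,\R/\Z)$, and regard elements of $\Lambda^kH$ as invariant $k$-forms on $J$.
Let $u:\Sigma\to J$ be a smooth map such that $u^*a$ represents $a$ for every $a\in H$.
Up to translation, giving $u$ is the same as choosing closed representatives of the classes in $H$ linearly.
We write $u_a:\Sigma\to\R/\Z$ for the evaluation of $u$ at $a$.
Choose a $3$-chain $Z$ with $\partial Z=u_*\Sigma-(-u)_*\Sigma$ and put
$$\nu_u(\xi)=\int_Z\xi\quad\bmod\Z,\qquad\xi\in\Lambda^3H.$$
If $U$ is a homotopy from $u_0$ to $u_1$, then
\begin{equation}\label{homotopy}
\nu_{u_1}(\xi)-\nu_{u_0}(\xi)=2\int_{[0,1]\times\Sigma}U^*\xi\quad\bmod\Z.
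\end{equation}
In particular, for a translation by $\eta\in J$ we have
\begin{equation}\label{translation}
\nu_{u+\eta}(\xi)=\nu_u(\xi)+2\eta(\kappa\xi).
\end{equation}

For a Riemann surface $X$ we use harmonic representatives, so that $u$ is the Abel--Jacobi map, and we put $\nu_X=\nu_u|_P$.
By \cite{Har} and \cite{P}, up to a universal sign, $2I$ is the composite of $(H^{\otimes3})'\to P$ with $\nu_X$.
Moreover, if $a,b,c\in H$ are pairwise orthogonal, then $I(a\otimes b\otimes c)$ is the volume modulo $\Z$ of a $3$-chain in $(\R/\Z)^3$ with boundary $(u_a,u_b,u_c)_*X$.

In an algebraic family of smooth curves, the $\nu_X$ form a section $\nu$ of the flat bundle of tori with fibers $\Hom(P,\R/\Z)$.
It is an admissible normal function \cite{Ha2}.
Brosnan and Pearlstein \cite{BP} proved that the zero locus of an admissible normal function on a smooth complex algebraic variety is algebraic.

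By a \emph{stable family} we mean a family $f:\cX\to B$ of stable curves of genus $g$ over a smooth connected projective complex curve, with smooth general fiber.
We write $\omega=\omega_{\cX/B}$, and $B^\circ$ for the set over which $f$ is smooth.
The dual graph $\Gamma_b$ of a fiber $X_b$ has a vertex $v$ for each component $C_v$, labelled by its geometric genus $g_v$.
It has an edge $e$ of length $\ell_e$ for each node with local equation $xy=t^{\ell_e}$.
It is a \emph{stable graph}: a finite connected metric graph with labels $g_v\ge0$ such that
$K(v)=2g_v-2+\operatorname{val}(v)$ is positive for every vertex $v$.

For such a graph $\Gamma$, let $\delta(\Gamma)$ be the total length and $r(x,y)$ the effective resistance.
Put
$$\tau(\Gamma)=\frac14\int_\Gamma\Bigl(\frac{d}{dy}r(x_0,y)\Bigr)^2dy,\qquad
\theta(\Gamma)=\sum_{v,w}K(v)K(w)r(v,w).$$
The first number is independent of $x_0\in\Gamma$.
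By Cinkir \cite[\S4]{Ci}, the $\lambda$-invariant of Zhang \cite{Z} is given by
\begin{equation}\label{lambda}
(8g+4)\lambda(\Gamma)=6(g-1)\tau(\Gamma)+\frac12\theta(\Gamma)+\frac{g+1}2\delta(\Gamma).
\end{equation}
The height of the Ceresa cycle of a stable family is a positive multiple of
$$\hgt(f)=(8g+4)\Bigl(\deg f_*\omega-\sum_{b\in B}\lambda(\Gamma_b)\Bigr).$$
De Jong and Shokrieh \cite[(1.3) and Theorem D]{dJS} proved that $\hgt(f)=0$ if and only if the curvature of the Hain--Reed line bundle vanishes on $B^\circ$.
This curvature is the pullback by $\nu$ of a $2$-form that vanishes along the flat sections of the bundle of tori \cite{HR}.
We use their theorem in the following form.

\begin{thm}[\cite{dJS}, \cite{HR}]\label{flat}
If $\nu$ is locally constant on $B^\circ$, then $\hgt(f)=0$.
\end{thm}

\section{The dual graph of a degenerating curve}
In this section, we show that $2I=0$ forces the dual graph of a degeneration to be hyperelliptic.

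\subsection{A criterion for a metric graph to be hyperelliptic}
A \emph{circuit} in a graph is an embedded circle.

\begin{defn}
Let $\Gamma$ be a stable graph. Let $\Gamma'$ be obtained by contracting the bridges and adding the labels of the identified vertices.
We call $\Gamma$ \emph{hyperelliptic} if $\Gamma'$ has an isometric involution $\iota$ that fixes every vertex with positive label and restricts to a reflection of every circuit.
\end{defn}

In this case $\iota$ acts as $-1$ on $H_1(\Gamma';\R)$, so $\Gamma'/\iota$ is a tree; compare \cite{Ch}.

Orient the edges of a metric graph $\Gamma$, and let $s$ denote arclength.
A \emph{harmonic form} is a form equal to $c_e\,ds$ on each edge $e$, where $\sum c_ee$ is a real cycle.
Each class in $H^1(\Gamma;\R)$ has a unique harmonic representative.
Integrating these forms gives an Abel--Jacobi map $u:\Gamma\to H_1(\Gamma;\R)/H_1(\Gamma;\Z)$, which is determined up to translation.
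For a closed path $\gamma:[0,\ell]\to\Gamma$, choose a lift $\tilde u$ of $u\circ\gamma$ and put
$$A(\gamma)=\int_0^\ell\tilde u\wedge d\tilde u+\tilde u(0)\wedge[\gamma]
\ \in\ \Lambda^2H_1(\Gamma;\R)/\Lambda^2H_1(\Gamma;\Z).$$
The right-hand side does not change when the starting point slides along $\gamma$.
Changing the lift by $m$ adds $2m\wedge[\gamma]$, and the failure of additivity for a product $\gamma\gamma'$ is $[\gamma]\wedge[\gamma']$.
Both are integral, so $A$ is a well-defined homomorphism on $H_1(\Gamma;\Z)$.

\begin{thm}\label{graph}
Let $\Gamma$ be a stable graph. Suppose that some Abel--Jacobi map $u$ satisfies
\begin{equation}\label{conditions}
A=0,\qquad 2u(v)=0\quad\text{whenever }g_v>0.
\end{equation}
Then $\Gamma$ is hyperelliptic.
\end{thm}

The proof rests on two lemmas. The first one replaces a congruence by an equality.

\begin{lem}\label{area}
Suppose that $\Gamma$ has no bridges and $A=0$.
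Let $\gamma$ be a circuit and $a,b$ harmonic forms with period zero along $\gamma$.
Write $a=dx$ and $b=dy$ on $\gamma$. Then
$$\int_\gamma(x\,dy-y\,dx)=0.$$
\end{lem}

\begin{proof}
For an edge $e$, let $e^*\in H^1(\Gamma;\Z)$ assign to a cycle its coefficient at $e$.
The classes $e^*$ with $e\not\subset\gamma$ span the annihilator of $[\gamma]$.
So we may assume that $a$ and $b$ represent $e_1^*$ and $e_2^*$, where $e_1\ne e_2$ are not in $\gamma$.
Let $\Gamma_0$ be obtained by deleting these two edges.
If it is disconnected, then $a=\pm b$ and there is nothing to prove. We assume that it is connected.
The coefficient of $a$ on $e_1$ equals the squared $L^2$-norm of $a$, and is positive because $e_1$ is not a bridge.
Likewise the coefficient of $b$ on $e_2$ is positive.

Cut $\Gamma$ at the midpoints of $e_1$ and $e_2$.
On the resulting graph we have $a=dx$ and $b=dy$, and $(x,y)$ sends the four new ends to points
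$$p,\quad p+(1,0),\quad q,\quad q+(0,1)$$
of the plane. By the maximum principle, the whole image lies in their convex hull $Q$.
The function $x$ is already defined when only $e_1$ is cut, so the maximum principle also gives $x(p)\le x\le x(p)+1$.
Similarly $y(q)\le y\le y(q)+1$.
Hence the segments $[p,p+(1,0)]$ and $[q,q+(0,1)]$ meet, and $Q$ has area $1/2$.
On $\Gamma_0$, the function $x$ lies between its values at the endpoints of $e_1$, which are larger than $x(p)$.
So the convex hull $Q_0$ of the image of $\Gamma_0$ misses $p$, and has area less than $1/2$.

Choose $k\in\R$ so that $w=x-ky$ has slope zero on $e_2$.
Let $\beta$ be a closed path in $\Gamma_0$ along which $w$ is first nondecreasing and then nonincreasing.
The values of $y$ on the two halves of $\beta$ at a given level of $w$ differ by at most the width of $Q_0$ at that level. Therefore
$$\Bigl|\int_\beta(x\,dy-y\,dx)\Bigr|=2\Bigl|\int_\beta y\,dw\Bigr|\le2\operatorname{area}(Q_0)<1.$$
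Since $A(\beta)=0$, this integral is an integer. Hence it is zero.

It remains to show that such paths generate $H_1(\Gamma_0;\Z)$.
The function $w$ on $\Gamma_0$ is harmonic away from the endpoints of $e_1$, and its outgoing slopes at all vertices add up to zero.
So there is a vertex $o$ such that the sum of the outgoing slopes is at most zero at every other vertex.
Given a vertex $v$, consider the vertices that can be reached from $v$ by a path along which $w$ is nonincreasing. Let $S$ consist of those among them where $w$ is smallest.
If $o\notin S$, all outgoing slopes at the vertices of $S$ are nonnegative, hence zero.
Then $S$ contains all its neighbors, and hence all vertices, which is absurd.
So there is a path $\beta_v$ from $o$ to $v$ along which $w$ is nondecreasing.
The closed paths $\beta_v\,e\,\beta_{v'}^{-1}$, where $e$ is an edge from $v$ to $v'$, have the required form and generate $H_1(\Gamma_0;\Z)$.
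\end{proof}

\begin{lem}\label{reflection}
Suppose that $\Gamma$ has no bridges and $A=0$.
Then every circuit $\gamma$ has a reflection $\iota_\gamma$ such that $u\circ\iota_\gamma=-u$ on $\gamma$.
\end{lem}

\begin{proof}
Let $\ell$ be the length of $\gamma$.
A \emph{chord} is a pair of distinct vertices of $\gamma$ that are joined by a path using no edge of $\gamma$.
If an arc of $\gamma$ is bounded by a chord and $\chi$ is its characteristic function, then $\chi\,ds$ is the restriction of a harmonic form. So is $ds$.

Take two distinct chords, with such functions $\chi$ and $\chi'$.
They divide $\gamma$ into four consecutive arcs of lengths $l_1,\dots,l_4$, one of which is zero if the chords share a point.
Let $\epsilon_i\in\R^2$ be the value of $(\chi,\chi')$ on the $i$-th arc.
Subtract from $\chi$ and $\chi'$ their mean values and apply Lemma \ref{area}.
The formula for the area of a quadrilateral gives
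$$0=\ell\int_\gamma(x\,dy-y\,dx)=\sum_{i<j<k}l_il_jl_k\det(\epsilon_j-\epsilon_i,\epsilon_k-\epsilon_i).$$
If the chords cross, we may take the $\epsilon_i$ to be $(0,0),(1,0),(1,1),(0,1)$.
Then every term is positive, which is impossible.
So we may take them to be $(1,0),(0,0),(0,1),(0,0)$ with $l_1,l_3>0$, and the sum is $l_1l_3(l_4-l_2)$.
Thus $l_2=l_4$. It follows that a single reflection of $\gamma$ exchanges the two points of every chord.
In particular, each component of the graph obtained by deleting the edges of $\gamma$ meets $\gamma$ in at most two points.

Let $j\,ds$ be the restriction to $\gamma$ of a harmonic form.
By the cycle condition, the jumps of $j$ at the points of each such component add up to zero.

If there is no chord, then every $j$ is constant and $\tilde u(s)=\tilde u(0)+s[\gamma]/\ell$.
So $A(\gamma)=2\tilde u(0)\wedge[\gamma]$.
Since $[\gamma]$ is primitive, $2u(0)$ lies on the circle $\R[\gamma]/\Z[\gamma]$.
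This gives the reflection.

Suppose that there is a chord $\{p,q\}$, and let $\iota_\gamma$ be the reflection exchanging $p$ and $q$.
The functions $j$ and $j\circ\iota_\gamma$ have the same jumps and the same integral, so they are equal.
Hence $u+u\circ\iota_\gamma$ is constant, with value $u(p)+u(q)$.
Start $\gamma$ at a fixed point of $\iota_\gamma$.
The path $\tilde u$ is symmetric about its midpoint, so again $A(\gamma)=2\tilde u(0)\wedge[\gamma]$.
Therefore $u(p)+u(q)=2u(0)$ lies on $\R[\gamma]/\Z[\gamma]$.
An arc of $\gamma$ and a simple path joining $p$ and $q$ outside $\gamma$ form another circuit $\gamma'$ with the chord $\{p,q\}$.
So $u(p)+u(q)$ also lies on $\R[\gamma']/\Z[\gamma']$.
These two circles meet only at $0$, since each circuit has an edge that is not in the other.
Thus $u(p)+u(q)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
Attach $g_v$ loops at each vertex $v$, and extend $u$ so that its new coordinates vanish on $\Gamma$.
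A new loop $\gamma$ at $v$ has $A(\gamma)=2\tilde u(v)\wedge[\gamma]=0$.
Now contract the bridges, on which $u$ is constant.
We obtain a graph $\Gamma^\sharp\supset\Gamma'$ with $A=0$, without bridges, and with all valences at least three.

The map $u$ is injective on $\Gamma^\sharp$. We recall the reason.
If $u(p)=u(q)$ and $p\ne q$, then some integral chain with boundary $q-p$ is orthogonal to all cycles.
It is therefore the gradient of a nonconstant function with integral slopes.
At most one edge can leave the set where this function is maximal, and that edge would be a bridge.

By Lemma \ref{reflection}, the image of $u$ is symmetric, and $\iota=u^{-1}\circ(-1)\circ u$ is an involution which reflects every circuit. In particular it is an isometry.
It preserves each new loop, and so it fixes the only point of valence at least three on that loop.
Its restriction to $\Gamma'$ has the required properties.
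\end{proof}

\subsection{The harmonic volume near a singular fiber}
Versions of the next proposition, in terms of group cohomology or $\ell$-adic cohomology, appear in \cite{CEL} and \cite{SS}.
We give a direct proof of the form we need.

\begin{prop}\label{local}
Let $f$ be a stable family and $b\in B$.
Suppose that, over a small circle around $b$, the section $\nu$ lifts to a continuous section of the vector bundle with fibers $\Hom(P,\R)$.
Then $\Gamma_b$ is hyperelliptic.
\end{prop}

\begin{proof}
Put $\Gamma=\Gamma_b$. A nearby fiber $\Sigma$ is a union of surfaces $\Sigma_v$ of genus $g_v$ and of annuli indexed by the edges.
On the annulus of $e$ take an angular coordinate $\alpha\in\R/\Z$ and a smooth monotone function $s$ of the radial coordinate, equal to $0$ and $\ell_e$ near the two ends, with $ds\wedge d\alpha\ge0$.
These functions define a map $\pi:\Sigma\to\Gamma$ which collapses $\Sigma_v$ to $v$.
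For one of the two orientations of the circle, the monodromy is represented by the diffeomorphism $\mu$ which is the identity on each $\Sigma_v$ and adds $s$ to $\alpha$ on each annulus.

We represent $H$ by linear combinations of three kinds of closed forms.
The first kind are the pullbacks of the harmonic forms of $\Gamma$. They represent $W=\pi^*H^1(\Gamma;\Z)$.
The second kind are symplectic pairs of forms supported in $g_v$ disjoint one-holed tori in each $\Sigma_v$.
Together with the first kind they represent $W^\perp$.
The third kind represent a basis of $H/W^\perp$, and are chosen to be constant multiples $c_e\,d\alpha$ on the annuli.
By Stokes' theorem $\sum c_ee$ is a cycle, so $\mu^*$ adds to such a form the form $\sum c_e\,ds$ of the first kind.
It fixes the other two kinds.
Hence our choice of representatives commutes with $\mu^*$.
Let $u:\Sigma\to J$ be the associated map.

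Trivialize the family over the universal cover $\R$ of the circle, so that $z\mapsto z+1$ corresponds to $\mu$.
Let $\tilde\nu_z\in\Hom(P,\R)$ be the given lift.
Let $d_z\in\Hom(P,\R)$ be the real number on the right-hand side of \eqref{homotopy}, for the linear homotopy from $u$ to the Abel--Jacobi map of the fiber at $z$.
It does not depend on translations of either map, since $\kappa P=0$.
It is continuous in $z$, and we have
$$d_{z+1}(\mu^*\xi)=d_z(\xi),\qquad\tilde\nu_{z+1}(\mu^*\xi)=\tilde\nu_z(\xi).$$
The difference $\tilde\nu_z-d_z$ is a lift of $\nu_u|_P$, so it is independent of $z$.
Hence it is invariant under $\mu^*$.
It follows that $\nu_u$ vanishes on $P\cap(\mu^*-1)P_\R$.

Consider the subgroup $M=W\wedge W\wedge H+W\wedge W^\perp\wedge W^\perp$ of $\Lambda^3H$.
On $H_\R$, the operator $\log\mu^*=\mu^*-1$ has image $W_\R$ and kernel $W_\R^\perp$.
Take it as the lowering operator of an $\mathfrak{sl}_2$ in $\mathfrak{sp}(H_\R)$. (If it is zero, then $M=0$.)
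The weights on $W$, $W^\perp$ and $H$ are at most $-1$, $0$ and $1$, so the weights on $M$ are negative.
In the representation $P_\R$, vectors of negative weight lie in the image of the lowering operator, which is $(\mu^*-1)P_\R$.
So $\nu_u$ vanishes on $M\cap P$, and $\nu_u|_M$ factors through $\kappa(M)$.
Since $\R/\Z$ is divisible, \eqref{translation} allows us to translate $u$ so that $\nu_u|_M=0$.

The functions $u_a$ with $a\in W$ now descend to an Abel--Jacobi map of $\Gamma$.
We check \eqref{conditions} for it.
The number $\nu_u(a\wedge a'\wedge c)$ can be computed from the map $(u_a,u_{a'},u_c)$ to $(\R/\Z)^3$.
It vanishes for a map into the union $S$ of the three coordinate $2$-tori, because $S=-S$ and $H_2(S)$ injects into $H_2((\R/\Z)^3)$.
In general we deform the map into $S$ and use \eqref{homotopy}.

Let $a\in W$, and let $a',c$ be a symplectic pair supported in a one-holed torus in $\Sigma_v$.
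A translation moves the map into $S$, and we obtain
$0=\nu_u(a\wedge a'\wedge c)=2u_a(v)$.

Next let $a,a'\in W$ and $c\in H$. Let $c_e$ be the period of $c$ around the annulus of $e$.
Every integral cycle $\gamma$ of $\Gamma$ is of the form $\sum c_ee$.
Deform $(u_a,u_{a'}):\Gamma\to(\R/\Z)^2$ to a map which sends the vertices to $0$ and the edges into the coordinate circles.
This deforms $(u_a,u_{a'},u_c)$ into $S$.
Integrating first over $\alpha$ in \eqref{homotopy}, we find that $\pm\nu_u(a\wedge a'\wedge c)$ is twice the signed area swept out by $\gamma$.
By Stokes' theorem, the expression
$$\int_\gamma(x\,dy-y\,dx)+x(0)\int_\gamma dy-y(0)\int_\gamma dx$$
also changes by twice this area.
At the start it is $A(\gamma)$ evaluated on $a\wedge a'$, and at the end it is an integer.
Thus $A=0$, and Theorem \ref{graph} applies.
\end{proof}

\section{The curves with half-integral harmonic volumes}
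In this section, we prove the main theorem.

\begin{thm}\label{main}
For every $g\ge3$ there is a finite subset $\mathcal E_g$ of the moduli space $\mathcal M_g$ such that the following are equivalent for all $X\notin\mathcal E_g$.
\begin{enumerate}
\item $X$ is hyperelliptic.
\item The harmonic volume of $X$ satisfies \eqref{table} in some symplectic basis.
\item The harmonic volume of $X$ satisfies $2I=0$.
\end{enumerate}
\end{thm}

We deduce it from the following statement about heights.

\begin{thm}\label{height}
Let $f$ be a non-isotrivial stable family such that every $\Gamma_b$ is hyperelliptic.
If $\hgt(f)=0$, then the smooth fibers of $f$ are hyperelliptic.
\end{thm}

\subsection{The $\lambda$-invariant of a hyperelliptic graph}
Fix a fiber $X_b$ whose graph $\Gamma$ is hyperelliptic.
By a \emph{cut} we mean either a bridge or a \emph{pair} $\{e,\iota e\}$ with $\iota e\ne e$.
Distinct cuts have no edge in common.
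We write $\ell_c$ for the length of an edge of the cut $c$.

A pair is the preimage of an edge of the tree $\Gamma'/\iota$.
So every cut $c$ divides $\Gamma$ into two connected sides $Y_c$ and $Y_c'$, which we also regard as subcurves of $X_b$.
Their arithmetic genera $h_c$ and $h_c'$ are positive by stability.
We have $h_c+h_c'=g$ for a bridge and $h_c+h'_c=g-1$ for a pair.
We name the sides so that one fixed vertex lies in every $Y_c'$.
Since $\Gamma'/\iota$ is a tree, the sides $Y_c$ of any two pairs are then nested or disjoint.

The next formula is due to Yamaki \cite{Y}, in a different normalization. We include a proof.

\begin{lem}\label{lambda formula}
We have
$$(8g+4)\lambda(\Gamma)=g\,\delta(\Gamma)+\sum_{\text{\rm bridges}}(4h_ch_c'-g)\ell_c+\sum_{\text{\rm pairs}}2h_ch_c'\ell_c.$$
\end{lem}

\begin{proof}
Contracting a bridge $c$ lowers $\tau$ by $\ell_c/4$ and $\theta$ by $2(2h_c-1)(2h_c'-1)\ell_c$.
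By \eqref{lambda}, it lowers both sides of the formula by $4h_ch_c'\ell_c$.
So we may assume that $\Gamma$ has no bridges and is not a point.

Regard the fixed points of $\iota$ as vertices, and let $T=\Gamma/\iota$.
This is a tree of total length $\delta/2$ whose leaves are images of fixed points.
Let $d$ be its distance function. Let $R(y)$ be the resistance in $T$ between $y$ and the set of all images of fixed points.
Splitting a current on $\Gamma$ into its even and odd parts gives
\begin{equation}\label{resistance}
r(x,y)+r(x,\iota y)=d(x,y)+R(x)+R(y).
\end{equation}
On an edge of $T$ we have $R=R_1R_2/(R_1+R_2)$, where $R_1,R_2$ are the resistances in the two directions and have slopes $1,-1$.
Hence $3R'^2=1+2(RR')'$.
At a vertex $v$ with $R(v)>0$, the outgoing slope of $R$ along a branch of resistance $R_j$ is $1-2R(v)/R_j$.
These slopes add up to $\operatorname{val}(v)-2$.

Put $m=\sum_{v\in T}(\operatorname{val}(v)-2)R(v)$. Take a fixed point $x_0$, and put $d_0=d(x_0,\cdot)$.
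Integration by parts gives $\int_T(RR')'=\int_Td_0'R'=-m$. By \eqref{resistance},
$$\tau=\frac18\int_T(d_0'+R')^2=\frac\delta{12}-\frac m3.$$
The vertices of $\Gamma$ which are not fixed have label zero, so $\sum_{v\in\Gamma}K(v)R(v)=2m$.
Since $K$ is $\iota$-invariant, \eqref{resistance} also gives
$$\theta=4\sum_{\text{pairs}}h_ch_c'\ell_c+4(g-1)m.$$
When we substitute these in \eqref{lambda}, the terms in $m$ cancel.
\end{proof}

\subsection{A vector bundle on the total space}
Let $\varphi$ be a function on $\Gamma$ with nonnegative integral values at the vertices and with slope $0$ or $\pm1$ on each edge.
Then $D_\varphi=\sum\varphi(v)C_v$ is a Cartier divisor on $\cX$: at a node $xy=t^\ell$, it has an equation $t^k$, $t^kx$ or $t^ky$.
A \emph{level} of $\varphi$ is a connected component of the graph obtained by deleting the edges of nonzero slope.
For a level $Z$, let $Z^+$ and $Z^-$ be the divisors of nodes at which $\varphi$ increases and decreases on leaving $Z$.
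The local equations show that
\begin{equation}\label{restriction}
\cO(D_\varphi)|_Z\cong\cO_Z(Z^+-Z^-),\qquad D_\varphi\cdot D_\psi=-\int_\Gamma\varphi'\psi'.
\end{equation}

Separating $X_b$ at the nodes which correspond to bridges gives connected subcurves $G$, called \emph{blocks}.
We have $H^0(X_b,\omega)=\bigoplus_GH^0(G,\omega_G)$.
The support of a form means the union of the components on which it is not identically zero.
Choose a basis $\omega_1,\dots,\omega_g$ of $H^0(X_b,\omega)$ such that each $\omega_i$ is supported in one block and, for every pair $c$, those $\omega_i$ which are supported in $Y_c$ form a basis of $H^0(Y_c,\omega_{Y_c})$.
This is possible because the $Y_c$ are nested or disjoint: in each block, we extend bases from the smaller sides to the larger ones.

Let $\cC_i$ consist of all the bridges, and of the pairs $c$ such that $\omega_i$ is supported in $Y_c$.
For $c\in\cC_i$, let $\varphi_{c,i}$ be $0$ on the side of $c$ which supports $\omega_i$, and $\ell_c$ on the other side.
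Put
$$\varphi_i=\sum_{c\in\cC_i}\varphi_{c,i},\qquad D_i=D_{\varphi_i}.$$

\begin{lem}\label{lift}
The form $\omega_i$ extends to a section $\tilde\omega_i$ of $\omega(-D_i)\subset\omega$ over a neighborhood of $X_b$.
\end{lem}

\begin{proof}
Fix a vertex $v$ in the support of $\omega_i$.
We claim that $Z^-\ne0$ for every level $Z$ of $\varphi_i$ which does not contain $v$.
Among the sides $Y_c$ of the pairs in $\cC_i$, let $\widehat Y$ be the smallest which contains $Z$. If there is none, let $\widehat Y=\Gamma$.
Take a shortest path in $\widehat Y$ from $Z$ to $v$. Its first edge belongs to some $c\in\cC_i$.
If $c$ is a bridge, the path crosses it towards $v$.
If $c$ is a pair, then $Y_c\subsetneq\widehat Y$, so $Z$ lies outside $Y_c$ and the edge enters $Y_c$.
In both cases $\varphi_i$ decreases. This proves the claim.

In particular, the subcurve $Y=\varphi_i^{-1}(0)$ is connected. Let $Y'$ be the complementary subcurve.
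If a section of $\cO(D_i)|_{Y'}$ vanishes on all levels higher than $Z$, then by \eqref{restriction} it restricts to a section of $\cO_Z(-Z^-)$, and so it vanishes on $Z$.
By descending induction, $H^0(Y',\cO(D_i))=0$.
It follows that $H^0(X_b,\cO(D_i))=H^0(Y,\cO_Y)=\C$.

Now apply Serre duality.
The first equality gives $H^1(Y',\omega_{Y'}(-D_i))=0$. So $H^0(X_b,\omega(-D_i))$ maps onto $H^0(Y,\omega(-D_i))=H^0(Y,\omega_Y)$, which contains $\omega_i$.
The second shows that $h^1(\omega(-D_i))$, and hence $h^0(\omega(-D_i))$, is the same on $X_b$ as on the nearby fibers.
So all sections on $X_b$ extend.
\end{proof}

\begin{lem}\label{generation}
The map $\bigoplus_i\cO(D_i)\to\omega$ defined by the $\tilde\omega_i$ is surjective along $X_b$.
If $Y$ is a side of a bridge, the summands for which $\omega_i$ is supported in $Y$ already surject along $Y$.
\end{lem}

\begin{proof}
Let $G$ be a block of positive arithmetic genus.
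It has no separating nodes, so $\omega_G$ is generated by its sections.
Indeed, every node lies on a circuit, which gives a form with nonzero residue there, and $h^0(\cO_G(p))=1$ for every smooth point $p$.
If $\omega_i$ generates $\omega_G$ at a point, then $\tilde\omega_i$ generates $\omega(-D_i)$ there.

Any other block is a smooth rational curve.
Join it through a chain of such blocks to a point $p$ of a block $G$ of positive genus.
If it lies in a side $Y$ of a bridge, this can be done inside $Y$.
Choose $\omega_i$ generating $\omega_G$ at $p$.
At each member of the chain, $\varphi_i$ decreases along one edge and increases along all the others, so $\omega(-D_i)$ has degree zero on it.
Since $\tilde\omega_i$ does not vanish at $p$, it vanishes nowhere on the chain.
\end{proof}

Suppose that every $\Gamma_b$ is hyperelliptic, and make these choices at each singular fiber.
The $\tilde\omega_i$ form a local basis of $f_*\omega$.
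We enlarge $f^*f_*\omega$ to a vector bundle $V$ by replacing $\bigoplus\cO\,\tilde\omega_i$ with $\bigoplus\cO(D_i)\,\tilde\omega_i$ near each singular fiber.
By Lemma \ref{generation}, we obtain an exact sequence of vector bundles
$$0\longrightarrow E\longrightarrow V\longrightarrow\omega\longrightarrow0.$$
The bundle $E$ has rank $g-1$, and its degree on every fiber is $-2(g-1)$.
We compute Chern classes on the minimal resolution $\widetilde\cX$ of $\cX$.
The sheaf $\omega$ pulls back to the relative dualizing sheaf of $\widetilde\cX$.

\begin{lem}\label{discriminant}
We have
$$2(g-1)c_2(E)-(g-2)c_1(E)^2=\hgt(f).$$
\end{lem}

\begin{proof}
Put $\chi=\deg f_*\omega$, let $F$ be a fiber, and put $D=\sum_iD_i$ at each singular fiber. Then
$$c_1(E)=\chi F+\sum_bD-\omega,\qquad2\ch_2(E)=\sum_b\sum_iD_i^2-\omega^2.$$
The left-hand side of the assertion is $c_1(E)^2-2(g-1)\ch_2(E)$, which equals
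$$g\,\omega^2-4(g-1)\chi-\sum_bq_b,\qquad q_b=2\,\omega\cdot D-D^2+(g-1)\sum_iD_i^2.$$
By \eqref{restriction}, the divisors attached to different cuts are orthogonal. So $q_b$ is a sum over the cuts.
We drop the index $c$.
A bridge contributes $\ell Y'$ to $h$ of the $D_i$ and $\ell Y$ to the other $h'$. Its term is
$$\bigl\{2(4hh'-g)+(h-h')^2-g(g-1)\bigr\}\ell=(4hh'-g)\ell.$$
A pair contributes $\ell Y'$ to $h$ of the $D_i$. Its term is
$$\bigl\{4hh'+2h^2-2h(g-1)\bigr\}\ell=2hh'\ell.$$
We conclude by Lemma \ref{lambda formula} and Noether's formula $\omega^2=12\chi-\sum_b\delta(\Gamma_b)$.
\end{proof}

\begin{lem}\label{subbundle}
If $\Gamma_b$ has a cut, then $E|_{X_b}$ has a subbundle $N$ with $0<\rk N<g-1$ and $\deg N=-2\rk N$.
\end{lem}

\begin{proof}
Suppose first that there is a bridge, with node $p$ and sides $Y,Y'$ of genera $h,h'$.
The functions $\varphi_i$ for which $\omega_i$ is supported in $Y'$ all have the same slopes on the bridge and on the edges of $Y$.
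So the corresponding $\cO(D_i)|_Y$ are isomorphic to one line bundle $L$, which has degree $-1$.
By Lemma \ref{generation}, the projection $E|_Y\to L^{\oplus h'}$ is surjective.
In the same way we obtain a surjection $E|_{Y'}\to L'^{\oplus h}$ with $\deg L'=-1$.
The fiber $E_p$ is the hyperplane in $L_p^{\oplus h'}\oplus L_p'^{\oplus h}$ given by an equation $\rho+\rho'=0$, where $\rho$ and $\rho'$ are nonzero linear forms on the two summands.
Extend $\rho$ and $-\rho'$ to constant surjections $L^{\oplus h'}\to L$ and $L'^{\oplus h}\to L'$.
They glue to a surjection from $E|_{X_b}$ to a line bundle of degree $-2$.
Its kernel $N$ has rank $g-2$ and degree $-2(g-2)$.

Suppose next that there is no bridge.
Take a pair $c$ for which $Y=Y_c$ is minimal. Let $p,q$ be its nodes, and put $Y'=Y_c'$ and $h'=h_c'$.
Let $S$ be the set of those $i$ for which $\omega_i$ is not supported in $Y$. It has $h'+1$ elements.
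Since $X_b$ is a single block, the map $\bigoplus_{i\in S}\cO(D_i)\to\omega$ is surjective along $Y'$.
We define $N|_{Y'}$ to be its kernel.
It has rank $h'$ and degree $-2h'$, because $c\notin\cC_i$ for $i\in S$.

By minimality, $\cO(D_i)|_Y$ is $\cO_Y$ for $i\in S$ and $\cO_Y(p+q)$ for $i\notin S$.
So the summands with $i\in S$ map to $\omega|_Y$ by sections $\eta_i$ of $\omega_Y(p+q)$.
By the residue theorem, the fibers $N_p$ and $N_q$ are the same hyperplane $U\subset\C^S$, consisting of those $x$ for which $\sum x_i\eta_i$ has no poles.
For $x\in U$, we can write uniquely $\sum_{i\in S}x_i\eta_i=\sum_{j\notin S}y_j\omega_j$.
Regard the constants $y_j$ as sections of $\cO_Y(p+q)$, which vanish at $p$ and $q$.
Then $(x,-y)$ is a section of $E|_Y$ with value $(x,0)$ at both nodes.
These sections span a trivial subbundle of $E|_Y$ which glues to $N|_{Y'}$.
The resulting $N$ has rank $h'$ and degree $-2h'$.
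\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{height}]
Suppose that the general fiber is not hyperelliptic.
If no $\Gamma_b$ has a cut, then $\hgt(f)=0$ means $g\,\omega^2=4(g-1)\deg f_*\omega$.
This is the case of equality in the slope inequality.
For a relatively minimal fibration which is not locally trivial, it occurs only if the general fiber is hyperelliptic; see \cite{CH}, \cite{Kon} and \cite[Proposition 2.4]{St}.
So some $\Gamma_b$ has a cut.

On a smooth fiber $X$, the bundle $E$ is the kernel of $H^0(\omega_X)\otimes\cO_X\to\omega_X$.
This kernel is stable if $X$ is not hyperelliptic, by Paranjape and Ramanan \cite{PR}.
Let $\mathcal H$ be an ample divisor on $\widetilde\cX$.
The $\mathcal H$-slopes of the subsheaves of $E$ are bounded above.
For a nonzero subsheaf of smaller rank, the slope on a general fiber $F$ is less than that of $E$ by at least $1/(g-1)^2$.
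Hence $E$ is stable with respect to $\mathcal H+nF$ for large $n$.
By Donaldson's theorem \cite{D}, it has a Hermitian--Einstein metric.
By Lemma \ref{discriminant}, equality holds in the Bogomolov--L\"ubke inequality, so this metric is projectively flat \cite[Chapter IV, \S4]{Ko}.

Pull back the subbundle $N$ of Lemma \ref{subbundle} to the fiber $\widetilde X_b$ of $\widetilde\cX$.
On the normalization of each component, the curvature formula for a subbundle shows that the slope of $N$ is at most that of $E$, with equality only if $N$ is parallel.
The sums of these slopes over the components are both $-2$.
So $N$ is parallel on every component.
The orthogonal projection onto $N$ is therefore a section over $\widetilde X_b$ of the local system of parallel sections of $\End E$.
It extends to a neighborhood of $\widetilde X_b$.
On a nearby non-hyperelliptic fiber it is a holomorphic idempotent other than $0$ and $1$.
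This contradicts stability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication from (1) to (2) is the theorem of Tadokoro \cite{T1}.
Condition (2) implies (3), because $2I$ factors through $P$, which is generated by the images of the tensors in \eqref{table}.
Let $\mathcal E_g$ be the set of non-hyperelliptic curves with $2I=0$.
Its preimage in the moduli space of curves with level $3$ structure is a locally closed algebraic subset, by \cite{BP}.
If it is infinite, it contains an algebraic curve.
By stable reduction, we obtain a non-isotrivial stable family $f$ with $\nu=0$ whose general fiber is not hyperelliptic.
Every $\Gamma_b$ is hyperelliptic by Proposition \ref{local}, and $\hgt(f)=0$ by Theorem \ref{flat}.
This contradicts Theorem \ref{height}.
\end{proof}

\begin{cor}\label{chow}
In each genus $g\ge3$, only finitely many non-hyperelliptic complex curves $X$ have an Abel--Jacobi embedding for which $X-X^-$ is zero in the integral Chow group of the Jacobian.
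All of them are defined over $\overline\Q$.
\end{cor}

\begin{proof}
These curves form a subset of $\mathcal E_g$ which is preserved by the automorphisms of the field $\C$.
A point of $\mathcal M_g(\C)$ with a finite orbit is algebraic.
\end{proof}

\section{A topological characterization of hyperelliptic families}
Proposition \ref{local} uses only the homotopy class of the section $\nu=\pm2I$.
This allows us to weaken the hypothesis on a family.

\begin{thm}\label{topological}
Consider a non-isotrivial algebraic family of smooth curves of genus $g\ge3$ over a smooth connected curve.
Its fibers are hyperelliptic if and only if the section $2I$ of the bundle of tori $\Hom(P,\R/\Z)$ is homotopic to the zero section.
\end{thm}

\begin{proof}
Only the ``if'' part needs a proof.
After a finite base change, we may assume that the family is the restriction of a stable family $f$ to a Zariski open set.
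By hypothesis, $\nu$ lifts to a continuous section of the bundle $\Hom(P,\R)$.
So every $\Gamma_b$ is hyperelliptic by Proposition \ref{local}.

The normal function $\nu$ corresponds to an admissible variation of mixed Hodge structure which is an extension of $\Z$ by $\Hom(P,\Z)$.
The existence of the lift means that the underlying extension of local systems splits.
By the theorem of the fixed part \cite{SZ}, the global flat sections form a constant subvariation, and it maps onto $\Z$.
So the extension is induced from a constant one, and $\nu$ is locally constant.
Now apply Theorems \ref{flat} and \ref{height}.
\end{proof}

\section{The harmonic volumes of real curves of genus three}
The preceding arguments do not apply to an isolated zero of $2I$.
For real curves of genus three, we can instead realize a value of $2I$ as the volume of an open set in a torus.

\begin{thm}\label{real}
Let $X$ be a compact Riemann surface of genus $3$ with an antiholomorphic involution.
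Then $2I=0$ if and only if $X$ is hyperelliptic.
\end{thm}

\begin{proof}
Suppose that $X$ is not hyperelliptic, and let $\sigma$ be the involution.
It preserves harmonic forms and reverses the intersection pairing.
So its fixed lattice $H^+\subset H$ is a primitive Lagrangian, and pairs perfectly with $H/H^+$.

The expression $(h,h'-\sigma h')\bmod2$ defines a symmetric bilinear form on $(H/H^+)\otimes\Z/2\Z$.
This space has an orthogonal summand of dimension one: take a non-isotropic vector if there is one, and otherwise a vector in the radical, which is nonzero since the dimension is odd.
So there are $h_1,h_2,h_3\in H$, giving a basis of $H/H^+$, such that $(h_1,a_2)$ and $(h_1,a_3)$ are even, where $a_i=h_i-\sigma h_i$.
For $k\in H^+$ we have $(k,a_j)=2(k,h_j)$.
After adding a suitable $k$ to $h_1$, we may therefore assume that $(h_1,a_2)=(h_1,a_3)=0$.
The $a_i$ are anti-invariant, and hence pairwise orthogonal.
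Since $\sigma$ reverses the orientation of $X$, it changes the sign of the harmonic volume. Thus
\begin{equation}\label{double}
\begin{split}
I(a_1\otimes a_2\otimes a_3)&=I(h_1\otimes a_2\otimes a_3)-I(\sigma h_1\otimes\sigma a_2\otimes\sigma a_3)\\
&=2I(h_1\otimes a_2\otimes a_3).
\end{split}
\end{equation}

The left-hand side is the volume bounded by the map $\psi:X\to(\R/\Z)^3$ with components $u_{h_i}-u_{h_i}\circ\sigma$.
For $k\in H^+$, the function $u_k-u_k\circ\sigma$ is constant.
So by Abel's theorem, $\psi(p)=\psi(q)$ if and only if $p+\sigma q$ and $q+\sigma p$ are linearly equivalent.
As $X$ is not hyperelliptic, this means that $p=q$ or that both points lie in the fixed set $X^\sigma$.
If $p\notin X^\sigma$, then $p$ and $\sigma p$ have distinct canonical images, so $\psi$ is an immersion at $p$.
Hence $\psi(X)$ is the union of the embedded surface $\psi(X\setminus X^\sigma)$ and at most one point.

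Let $n$ be the multiplicity function of a $3$-chain with boundary $\psi_*X$.
It is integer-valued and locally constant off $\psi(X)$.
Along each component of the embedded surface, it takes two consecutive values on the two sides.
Since $\psi\circ\sigma=-\psi$, the currents defined by $n(x)$ and $n(-x)$ have the same boundary.
They also have the same integral, so $n(x)=n(-x)$.
Now $X\setminus X^\sigma$ is either connected or has two components exchanged by $\sigma$.
So the same two values $m$ and $m+1$ occur along every component.
Every component of the complement of $\psi(X)$ is adjacent to the embedded surface, because a point does not separate the torus.
Therefore $n$ takes exactly the values $m$ and $m+1$, each on a nonempty open set.
Its integral lies strictly between $m$ and $m+1$.
By \eqref{double}, we have $2I\ne0$.
\end{proof}

\end{document}
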